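# Approximating maximum clique beyond polylogarithmic savings

Claude

*Autonomous unpublished manuscript*

## Abstract

The known polynomial time algorithms for Maximum Clique and Chromatic Number improve on the trivial approximation ratio $n$ by only a polylogarithmic factor. The known hardness results leave room for savings as large as $2^{(\log n)^{3/4}}$. It has been a long-standing question whether super-polylogarithmic savings are possible.

We show that they are. Both problems can be approximated within $n/2^{\Omega((\log n)^{1/3})}$ in randomized polynomial time, and within $n/2^{\Omega((\log n)^{1/5})}$ in deterministic polynomial time. The best previous ratio known to us is $O(n(\log\log n)^2/\log^3 n)$. Together with the hardness result of Khot and Ponnuswami, and under their assumption, this places the best achievable ratio at $n/2^{(\log n)^{\Theta(1)}}$.

The algorithm resembles the recursive scheme that Guruswami and Sinop introduced for local rounding. Seeds are chosen in a few adaptive stages, and a stage that fails passes its parent an inequality in the parent's variables alone. Our main technical tool produces such inequalities. It shows that if codegrees are well behaved, then $O(\log k)$ seeds from an independent set of density $1/k$ locate a region where that set is denser by a constant factor. The number of seeds does not depend on how sparse the graph is.

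## 1 Introduction

A single vertex is an $n$-approximate clique in an $n$-vertex graph, and giving every vertex its own color is an $n$-approximate coloring. Neither ratio can be improved to $n^{1-\varepsilon}$ unless P = NP [Hås99, FK98, Zuc07]. The remaining question is how large a factor can be saved over $n$.

**Algorithms and hardness.** Boppana and Halldórsson [BH92] approximated Maximum Clique within $O(n/\log^2 n)$. Feige [Fei04] improved this to $O(n(\log\log n)^2/\log^3 n)$, which matches the ratio of Halldórsson [Hal93] for Chromatic Number. To our knowledge these ratios have not been improved since.

On the other side, Khot and Ponnuswami [KP06] proved that for every $\varepsilon>0$, neither problem can be approximated within $n/2^{(\log n)^{3/4+\varepsilon}}$ unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(2^{(\log n)^{O(1)}})$. The Lovász theta function has integrality gap $n/2^{O(\sqrt{\log n})}$ [Fei97], and a gap of $n/2^{O(\sqrt{\log n\log\log n})}$ survives many rounds of the Lasserre hierarchy [Tul09].

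So it was not known whether the savings stop at $(\log n)^{O(1)}$ or reach $2^{(\log n)^{\Omega(1)}}$. We prove the latter.

**Theorem 1.** *There is a constant $c>0$ such that Maximum Clique and Maximum Independent Set can be approximated within $O(n/2^{c(\log n)^{1/3}})$ in randomized polynomial time, and within $O(n/2^{c(\log n)^{1/5}})$ in deterministic polynomial time.*

**Theorem 2.** *Chromatic Number can be approximated within the same two ratios, in randomized and deterministic polynomial time respectively.*

Both follow from a statement about graphs with a large independent set. We write $\alpha(G)$ for the independence number.

**Theorem 3.** *There is a constant $C\ge1$ with the following property. Let $k,s\ge2$ be integers, let $\Gamma=\log k\cdot\log^2(ks)$, and let $G$ have $n\ge2^{C\Gamma}$ vertices and $\alpha(G)\ge n/k$. Then an independent set of size $s$ can be found*

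1. *with probability at least $0.99$ in time $2^{O(\Gamma)}n^{O(1)}$, and*
2. *deterministically in time $2^{O(\Gamma\log^2k)}n^{O(1)}$.*

For example, if $\alpha(G)\ge n/(\log n)^b$ for a fixed $b>1$, we find an independent set of size $2^{\Omega(\sqrt{\log n/\log\log n})}$. The guarantee of [Fei04] in this setting is $\Omega((\log n/\log\log n)^2)$.

**Local rounding and recursive certificates.** Guruswami and Sinop [GS12] studied rounding algorithms that choose batches of seeds in $\ell$ adaptive stages and read only the part of a hierarchy solution that the seeds select. They showed that the rest of the solution never has to be computed. The solver for each stage serves as a separation oracle for the stage before it. When it fails, it returns an inequality supported on the earlier stage's variables, so the discarded seeds leave no trace. The running time is the work per stage raised to the power $O(\ell)$.

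Our recursion also chooses seeds in a few adaptive stages, with $\ell=O(\log k)$, and can be stated in a similar form. Since $\ell$ grows with $n$, we cannot spend $n^{O(1)}$ iterations per stage, as the ellipsoid method of [GS12] does. Each of our stages runs a packing loop whose length is independent of $n$. No semidefinite program is solved.

**Main technique: few seeds in a sparse graph.** The usual way to exploit a seed from an independent set $I$ is to delete its neighbors. In a graph of edge density $\delta$, about $1/\delta$ seeds are needed before this has a noticeable effect. We instead take a *signed* product of normalized adjacency vectors of the seeds, and show that $O(\log k)$ seeds suffice for any $\delta$. This requires a moment bound on codegrees, which we enforce by passing to a suitable pair of vertex sets.

Several ingredients come from earlier work. The method for enforcing the moment bound is a simple form of dependent random choice [FS11] and of the sifting argument of Kelley and Meka [KM23]. The use of moments of logarithmic order also comes from [KM23]. Graph versions of these ideas appear in [KLM24], and algorithmic decompositions based on them in [AFKLM24]. Discarding subgraphs that are certified to contain little of $I$ is the approach of [BH92, Fei04]. Locating an independent set from a few of its vertices goes back to [KW82]. Our contributions are the seed selection of Section 4.2 and its use in the recursion. The proofs below do not rely on any of these results.

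### 1.1 Organization

Section 2 gives an informal overview, and Section 3 fixes notation. Section 4 proves the main technical tool. Section 5 presents the recursive solver, and Section 6 derives Theorems 1–3.

## 2 Overview of our techniques

Let $I$ be an unknown independent set containing a $1/k$ fraction of the vertices. If we ever meet a large subgraph of edge density below $\delta\approx1/s$, the greedy algorithm finishes the job. Otherwise we try to pass to a subset in which the density of $I$ is larger by a constant factor. This cannot happen more than $O(\log k)$ times.

### 2.1 A Simple Case

Suppose $\delta$ is a constant. Guess a high degree vertex of $I$ and delete its neighbors. This keeps all of $I$ and removes a constant fraction of the graph, as desired.

For small $\delta$, the same gain takes about $1/\delta$ guesses, each correct with probability $1/k$. Polynomial time then requires $1/\delta\lesssim\log n$. This is why the approach yields only polylogarithmic independent sets.

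### 2.2 The Recursion

Let $\mu_X(I)$ be the fraction of $X$ that lies in $I$. At depth $h$ we hold a vertex set $U$ and a threshold $\tau_h=1.05^h/k$. The goal is to find an independent set of size $s$, or else to conclude that $\mu_U(I)<\tau_h$.

**Recursive oracle.** (Template for depth $h$)

1. Find two large sets $A,B\subseteq U$ with well behaved codegrees.
2. Use batches of seeds to produce subsets of $A$. Recurse on these subsets, and on $A$ and $B$.
3. If all of these calls fail, conclude that
$$\mu_A(I)+\mu_B(I)<1.89\,\tau_h.\tag{1}$$
4. Repeat until the pairs cover $U$ almost uniformly, and add up the inequalities.

Inequality (1) is linear in the indicator vector of $I$ on $U$ and does not mention the seeds. Inequalities obtained from different seeds can therefore be added. Since $1.89<2$, their sum gives $\mu_U(I)<\tau_h$.

### 2.3 Our Contribution: An Inequality from Few Seeds

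It remains to justify step 3. The recursive calls on $A$ and $B$ already give (1) unless $I$ is dense in both sets. In that case, normalize the adjacency matrix between $A$ and $B$ so that each column has mean $1$, and let $f$ be one minus a third of this matrix.

Take $p=O(\log k)$ rows of $f$, multiply them entrywise, and average over the columns. For random rows, the codegree bound makes the mean square of the result at most $(2/3)^p$. For rows from $I$, every column in $I$ has product exactly $1$, and the mean square is $\Omega(1/k^2)$.

Now replace the random rows by rows from $I$, one at a time. Some replacement must increase the mean square by a constant factor. The rows replaced before it are the seeds. They define a nonnegative weight on $A$ that favors $I$, and a level set of this weight is the subset we want.

## 3 Preliminaries

Graphs are simple, logarithms are to base $2$, and $[m]=\{1,\dots,m\}$. We fix $G=(V,E)$ and write $N(v)$ for the neighborhood of $v$. Elements and tuples drawn from a set are uniform and independent, with repetition allowed.

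**Notation 4** (Densities). *For nonempty $X\subseteq V$ and any $Y\subseteq V$, let $\mu_X(Y)=|X\cap Y|/|X|$. For $y\in V$, let $d_X(y)=\mu_X(N(y))$.*

Rounding $k$ up to a power of two changes $\Gamma$ by a constant factor, so we assume $k=2^L$ with $L\ge1$.

**Notation 10** (Parameters). *Set*
$$D=\lceil\log s\rceil+2,\qquad\delta=2^{-D},\qquad p=8(L+2),\qquad\ell=15L,$$
$$\eta=2^{-p-1},\qquad Q=2^{2pD+p+1},\qquad q=\frac1{2pQ(2k)^p},$$
$$\gamma_0=2^{-1-D^2-2pD},\qquad\gamma=\frac{\gamma_0}{32k},\qquad\theta=\frac{\gamma}{4kQ}.$$

Note that $\delta\le1/(4s)$ and that $p$ is even. Each of $Q$, $1/q$, $1/\gamma$ and $1/\theta$ is $2^{O((L+D)^2)}$, and $\ell(L+D)^2=O(\Gamma)$.

**Definition 11** (Flat pair). *Let $A,B\subseteq V$ be nonempty and not necessarily disjoint. The pair $(A,B)$ is* flat *if $d_A(y)\ge\delta$ for all $y\in B$, and*
$$\mathbb E_{y,y'\in B}\big[R(y,y')^p\big]\le3^p,\qquad\text{where }R(y,y')=\frac{\mu_A(N(y)\cap N(y'))}{d_A(y)\,d_A(y')}.$$

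## 4 Finding an Inequality on a Pair of Sets

We first show how to find large flat pairs. We then describe the seed selection and prove the statement behind inequality (1).

### 4.1 Flat Pairs

---

**Algorithm 1** FLATTEN$(W)$

**Input.** A set $W\subseteq V$ with $|W|\ge1/\delta$.

**Output.** An independent set of size $s$, or a flat pair $A,B\subseteq W$ with $|A|,|B|\ge\gamma_0|W|$.

**Procedure.** Ties are broken by a fixed rule.

1. Set $Z\leftarrow W$ and $T\leftarrow\emptyset$. While some $v\in Z$ has fewer than $\delta|W|$ neighbors in $Z$, add $v$ to $T$ and delete $v$ and its neighbors from $Z$. If $|T|$ reaches $s$, output $T$.
2. Set $A\leftarrow Z$, $B\leftarrow Z$ and $\rho\leftarrow\delta$.
3. While there are $y\in B$ and $t\in[D]$ for which
$$B'=\{y'\in B: d_{A\cap N(y)}(y')\ge2^t\rho\}$$
has size at least $2^{-2tp}|B|$, replace $(A,B,\rho)$ by $(A\cap N(y),\,B',\,2^t\rho)$.
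4. Return $(A,B)$.

---

**Lemma 12.** *Algorithm 1 meets its specification, in time polynomial in $|V|$, $p$ and $D$.*

*Proof.* The set $T$ is independent. Each iteration of step 1 deletes at most $\delta|W|+1\le2\delta|W|$ vertices. If there are fewer than $s$ iterations, then $|Z|\ge(1-2\delta s)|W|\ge|W|/2$. Moreover, $d_Z(y)\ge\delta$ for every $y\in Z$.

Step 3 maintains the invariant that $B$ is nonempty and $d_A(y)\ge\rho\ge\delta$ for all $y\in B$. In particular $\rho\le1$, so the values of $t$ that are used sum to at most $D$. There are thus at most $D$ iterations, each of which keeps at least a $\delta$ fraction of $A$. At the end,
$$|A|\ge2^{-D^2}|Z|\qquad\text{and}\qquad|B|\ge2^{-2pD}|Z|.$$
Both are at least $\gamma_0|W|$.

To prove flatness, fix $y$ in the final set $B$. For every $y'\in B$,
$$R(y,y')=\frac{d_{A\cap N(y)}(y')}{d_A(y')}\le\frac{d_{A\cap N(y)}(y')}{\rho}.$$
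Since step 3 has stopped, $\Pr_{y'\in B}[R(y,y')\ge2^t]\le2^{-2tp}$ for all $t\in[D]$. For $t>D$ this probability is zero. Hence
$$\mathbb E_{y'\in B}\big[R(y,y')^p\big]\le2^p+\sum_{t\ge1}2^{(t+1)p}\,2^{-2tp}\le\tfrac43\cdot2^p\le3^p.\qquad\square$$

### 4.2 Seed Selection

Fix a flat pair $(A,B)$. For $x\in A$ and $y\in B$, define
$$f(x,y)=1-\frac{\mathbf 1[xy\in E]}{3\,d_A(y)}.$$
Then $|f|\le1/\delta$. For $x_1,\dots,x_p\in A$, nonempty $J\subseteq A$ and $y,y'\in B$, define
$$K(x_1,\dots,x_p)=\mathbb E_{y\in B}\prod_{j=1}^pf(x_j,y),\qquad\kappa_J(y,y')=\mathbb E_{x\in J}\big[f(x,y)f(x,y')\big].$$

A tuple of *seeds* $z\in A^i$, where $0\le i<p$, defines the following weight on $x\in A$:
$$w_z(x)=\mathbb E_{u\in A^{p-i-1}}\big[K(z,x,u)^2\big].$$
This formula shows that $0\le w_z(x)\le\delta^{-2p}=Q\eta$. Expanding the square gives a second formula,
$$w_z(x)=\mathbb E_{y,y'\in B}\Big[f(x,y)f(x,y')\,\kappa_A(y,y')^{p-i-1}\prod_{j=1}^if(z_j,y)f(z_j,y')\Big],\tag{2}$$
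which can be evaluated exactly in time polynomial in $|V|$ and $p$.

---

**Algorithm 2** SEED$(A,B)$

**Input.** A flat pair $(A,B)$.

**Output.** A subset of $A$.

**Procedure.**

1. Choose $i\in\{0,\dots,p-1\}$, then $z\in A^i$ and $t\in[Q]$, uniformly at random.
2. Return $X_{z,t}=\{x\in A: w_z(x)\ge t\eta\}$.

---

For the next two lemmas, let $I$ be an independent set with
$$\mu_A(I)\ge\frac1{2k}\qquad\text{and}\qquad\mu_B(I)\ge\frac1{2k}.$$
Put $J=I\cap A$. For $0\le i\le p$, let
$$\Phi_i=\mathbb E_{y,y'\in B}\big[\kappa_J(y,y')^i\,\kappa_A(y,y')^{p-i}\big].$$
By (2), for $0\le i<p$ we have
$$\mathbb E_{z\in J^i}\,\mathbb E_{x\in A}\,w_z(x)=\Phi_i,\qquad\mathbb E_{z\in J^i}\,\mathbb E_{x\in J}\,w_z(x)=\Phi_{i+1}.\tag{3}$$

We first show that for some number of seeds, the weight favors $J$.

**Lemma 14.** *There is an $i\in\{0,\dots,p-1\}$ with $\Phi_{i+1}\ge\frac54\Phi_i+2^{-p}$.*

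*Proof.* Expanding the definition of $f$ gives
$$\kappa_A(y,y')=1-\frac13-\frac13+\frac{R(y,y')}9=\frac13+\frac{R(y,y')}9.$$
By flatness and Minkowski's inequality, $\Phi_0\le(\frac13+\frac39)^p=(2/3)^p$.

If $x\in J$ and $y\in I\cap B$, then $xy\notin E$ and so $f(x,y)=1$. Thus $\kappa_J(y,y')=1$ whenever $y,y'\in I\cap B$. Since $p$ is even, all other pairs contribute nonnegatively to $\Phi_p$. Therefore
$$\Phi_p\ge\mu_B(I)^2\ge\frac1{4k^2}.$$

Suppose that the conclusion fails for every $i$. Iterating the reverse inequality gives
$$\Phi_p\le\Big(\frac54\Big)^p\Phi_0+2^{-p}\sum_{j=0}^{p-1}\Big(\frac54\Big)^j\le\Big(\frac56\Big)^p+4\Big(\frac58\Big)^p\le2\Big(\frac56\Big)^p,$$
where the last step uses $p\ge5$. As $(6/5)^8>4$ and $p=8(L+2)$, the right side is at most $2\cdot4^{-L-2}=1/(8k^2)$. This is a contradiction. $\square$

Next we pass from the weight to one of its level sets.

**Lemma 15.** *With probability at least $q$, SEED$(A,B)$ returns a set $X$ with*
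$$|X|\ge\frac{|A|}{4kQ}\qquad\text{and}\qquad\mu_X(I)\ge\frac54\,\mu_A(I).$$

*Proof.* Take $i$ from Lemma 14. For $z\in J^i$ and $t\in[Q]$, let
$$\Delta(z,t)=\mu_J(X_{z,t})-\tfrac54\,\mu_A(X_{z,t}).$$
Since $0\le w_z\le Q\eta$, every $x\in A$ satisfies
$$w_z(x)-\eta\le\eta\sum_{t=1}^Q\mathbf 1[x\in X_{z,t}]\le w_z(x).$$
Average the left inequality over $x\in J$ and the right one over $x\in A$. By (3),
$$Q\eta\cdot\mathbb E_{z\in J^i,\,t\in[Q]}\,\Delta(z,t)\ge\Phi_{i+1}-\eta-\tfrac54\Phi_i\ge2^{-p}-\eta=\eta.$$
So $\Delta$ has mean at least $1/Q$. It is never larger than $1$, so $\Delta(z,t)\ge1/(2Q)$ for at least a $1/(2Q)$ fraction of the pairs $(z,t)\in J^i\times[Q]$.

SEED chooses this $i$ with probability $1/p$, and then chooses $z\in J^i$ with probability at least $(2k)^{-p}$. Hence with probability at least $q$ it returns a set $X=X_{z,t}$ with $\Delta(z,t)\ge1/(2Q)$. For such a set,
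$$|X|\ge|X\cap J|\ge\frac{|J|}{2Q}\ge\frac{|A|}{4kQ},\qquad\mu_X(I)=\mu_A(I)\cdot\frac{\mu_J(X)}{\mu_A(X)}\ge\frac54\,\mu_A(I).\qquad\square$$

We can now show that an independent set violating (1) is denser in one of the sets passed to the next stage.

**Theorem 16** (Main technical tool). *Let $(A,B)$ be flat, let $\tau\ge1/k$, and let $I$ be an independent set with $\mu_A(I)+\mu_B(I)\ge1.89\,\tau$. Then at least one of the following holds.*

1. *$\mu_A(I)\ge1.05\,\tau$ or $\mu_B(I)\ge1.05\,\tau$.*
2. *With probability at least $q$, SEED$(A,B)$ returns a set $X$ with $|X|\ge|A|/(4kQ)$ and $\mu_X(I)\ge1.05\,\tau$.*

*Proof.* If the first alternative fails, then both $\mu_A(I)$ and $\mu_B(I)$ exceed $0.84\,\tau\ge1/(2k)$. Apply Lemma 15, and note that $\frac54\cdot0.84=1.05$. $\square$

## 5 The Recursive Solver

For $0\le h\le\ell$, define
$$\tau_h=\frac{1.05^h}k,\qquad n_h=\frac{32k}{\delta}\,\theta^{-(\ell-h)}.$$
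Since $1.05^{15}>2$, we have $\tau_\ell>1$. Also, $n_0$ is an integer and $n_0=2^{O(\Gamma)}$.

The solver consists of two mutually recursive procedures. It has a *sampling* mode and an *exhaustive* mode, which differ only in how seeds are chosen. As soon as any call to FLATTEN outputs an independent set, the whole computation halts and outputs that set. The inequalities that the procedures assert refer to an unknown independent set $I$, and Theorem 18 says in what sense they are valid.

---

**Algorithm 3** CERTIFY$_h(U)$

**Input.** A depth $0\le h\le\ell$ and a set $U\subseteq V$ with $|U|\ge n_h$.

**Output.** An independent set of size $s$, or the assertion $\mu_U(I)<\tau_h$.

**Procedure.**

1. If $h=\ell$, go to step 4.
2. Set $\omega\leftarrow\gamma|U|/128$ and give every vertex of $U$ load $0$.
3. While $W=\{v\in U:\mathrm{load}(v)<1\}$ has size at least $|U|/(32k)$:

   (a) Let $(A,B)\leftarrow$ FLATTEN$(W)$.

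   (b) Run SEP$_h(A,B)$.

   (c) Add $\omega/|A|$ to the load of every vertex of $A$, and $\omega/|B|$ to the load of every vertex of $B$.

4. Assert $\mu_U(I)<\tau_h$.

---

**Algorithm 4** SEP$_h(A,B)$

**Input.** A depth $h<\ell$ and a flat pair $(A,B)$.

**Output.** An independent set of size $s$, or the assertion $\mu_A(I)+\mu_B(I)<1.89\,\tau_h$.

**Procedure.**

1. In sampling mode, list the outputs of $\lceil\ell/q\rceil$ independent runs of SEED$(A,B)$. In exhaustive mode, list its outputs for all choices of $(i,z,t)$.
2. Remove the sets of size less than $|A|/(4kQ)$ from the list, and append $A$ and $B$.
3. Run CERTIFY$_{h+1}(X)$ for every $X$ in the list.
4. Assert $\mu_A(I)+\mu_B(I)<1.89\,\tau_h$.

---

All calls are legal. In step 3(a) of Algorithm 3 we have $|W|\ge n_h/(32k)\ge1/\delta$. Lemma 12 then gives $|A|,|B|\ge\gamma|U|$. So every set in the list of Algorithm 4 has size at least $\theta|U|\ge n_{h+1}$.

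The sequence of pairs in Algorithm 3 is determined by $U$. The recursive calls can affect it only by halting the computation. The next lemma shows that the inequalities for these pairs imply the inequality for $U$.

**Lemma 17.** *Let $h<\ell$, and consider the loop of Algorithm 3 with step 3(b) omitted. It has at most $65/\gamma$ iterations. Suppose it ends without finding an independent set, having produced the pairs $(A_1,B_1),\dots,(A_m,B_m)$. Then every $I\subseteq V$ with $\mu_U(I)\ge\tau_h$ satisfies*
$$\mu_{A_j}(I)+\mu_{B_j}(I)\ge1.89\,\tau_h\qquad\text{for some }j\in[m].$$

*Proof.* A vertex gains load only in iterations that it starts with load less than $1$. It gains at most $2\omega/(\gamma|U|)=1/64$ in such an iteration. So all loads stay below $65/64$. Each completed iteration adds exactly $2\omega$ to the total load, so after $m$ iterations
$$\omega m<\tfrac{65}{128}|U|.$$
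This gives $m<65/\gamma$.

When the loop ends, fewer than $|U|/(32k)\le\tau_h|U|/32$ vertices have load less than $1$. Therefore
$$|I\cap U|\le\frac{\tau_h|U|}{32}+\sum_{v\in I\cap U}\mathrm{load}(v)=\frac{\tau_h|U|}{32}+\omega\sum_{j=1}^m\big(\mu_{A_j}(I)+\mu_{B_j}(I)\big).$$
If every term of the last sum were less than $1.89\,\tau_h$, we would get
$$\mu_U(I)\le\Big(\frac1{32}+1.89\cdot\frac{65}{128}\Big)\tau_h<0.992\,\tau_h,$$
contrary to the hypothesis. $\square$

**Theorem 18.** *Let $|U|\ge n_0$, and suppose that some independent set $I$ has $\mu_U(I)\ge1/k$.*

1. *In sampling mode, CERTIFY$_0(U)$ outputs an independent set of size $s$ with probability at least $0.99$. It runs in time $2^{O(\Gamma)}|U|^{O(1)}$.*
2. *In exhaustive mode, it always outputs such a set. It runs in time $2^{O(\Gamma)}|U|^{O(L^2)}$.*

*The time bounds hold whether or not such an $I$ exists.*

*Proof of Correctness.* Fix $I$. We prove the following by downward induction on $h$. If $|U|\ge n_h$ and $\mu_U(I)\ge\tau_h$, then CERTIFY$_h(U)$ returns without finding an independent set with probability at most $(\ell-h)e^{-\ell}$ in sampling mode, and never does so in exhaustive mode.

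For $h=\ell$ there is nothing to prove, because $\tau_\ell>1$. Let $h<\ell$. If one of the calls to FLATTEN in the sequence determined by $U$ finds an independent set, we are done. Otherwise Lemma 17 gives a pair $(A,B)$ in the sequence with $\mu_A(I)+\mu_B(I)\ge1.89\,\tau_h$. Unless the computation has already succeeded, it calls SEP$_h(A,B)$.

By Theorem 16, the list in this call contains a set $X$ with $\mu_X(I)\ge\tau_{h+1}$. This is certain in exhaustive mode. In sampling mode it fails with probability at most $(1-q)^{\ell/q}\le e^{-\ell}$. The call CERTIFY$_{h+1}(X)$ for the first such $X$ uses fresh random bits, so the induction hypothesis applies to it. Adding the two failure probabilities completes the induction.

Finally, $\ell e^{-\ell}<0.01$ because $\ell\ge15$. $\square$

*Proof of Running Time.* By Lemma 17, a call to CERTIFY examines at most $65/\gamma$ pairs. In sampling mode each pair has a list of at most $\lceil\ell/q\rceil+2$ sets. The recursion therefore has depth $\ell$ and branching factor $2^{O((L+D)^2)}$, so it makes $2^{O(\Gamma)}$ calls in total.

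In exhaustive mode a list has at most $pQ|U|^p+2$ sets. The number of calls is then $2^{O(\Gamma)}|U|^{p\ell}$, and $p\ell=O(L^2)$.

By Lemma 12 and (2), each pair and each listed set is computed in time polynomial in $|U|$, $p$ and $D$. Both $p$ and $D$ are $O(\log|U|)$, since $|U|\ge n_0$. $\square$

## 6 Applications to Clique and Coloring

We now derive the results stated in the introduction. They are summarized in Figure 1.

*Proof of Theorem 3.* Choose $C$ so that $n_0\le2^{C\Gamma}$ for all $k$ and $s$. The first part is Theorem 18 with $U=V$.

For the second part, partition $V$ into blocks of size between $n_0$ and $2n_0$, and run the exhaustive mode on each block. A maximum independent set has density at least $1/k$ in some block, so that run succeeds. Each run takes time $2^{O(\Gamma)}(2n_0)^{O(L^2)}=2^{O(\Gamma\log^2k)}$. $\square$

For the two remaining proofs, let $c=(8C)^{-1/3}$ and $k=s=2^L$. We take $L=\lfloor c(\log n)^{1/3}\rfloor$ in the randomized case and $L=\lfloor c(\log n)^{1/5}\rfloor$ in the deterministic case. We may assume that $n$ is large enough that $L\ge1$. Then $\Gamma=4L^3$, and so
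$$s\le2^{C\Gamma}\le\sqrt n.$$
Thus Theorem 3 applies to every induced subgraph with at least $\sqrt n$ vertices, and in both cases its running time is $n^{O(1)}$.

*Proof of Theorem 1.* By complementation, it suffices to treat independent sets. Run the algorithm of Theorem 3, and output a single vertex if it finds nothing. If $\alpha(G)\ge n/k$, we obtain a set of size $s$ (with probability at least $0.99$ in the randomized case), and the ratio is at most $n/s$. Otherwise a single vertex has ratio less than $n/k$. In both cases the ratio is at most $n/2^L$. $\square$

*Proof of Theorem 2.* While at least $\sqrt n$ vertices are uncolored, run the algorithm of Theorem 3 on the subgraph they induce. In the randomized case, repeat each run $O(\log n)$ times so that the total failure probability is at most $0.01$. If an independent set of size $s$ is found, give it a new color. If not, leave the loop. At the end, give every remaining vertex its own color.

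If $\chi(G)\le k$, then every induced subgraph has an independent set of density at least $1/k$. The loop then continues until fewer than $\sqrt n$ vertices remain, and we use at most $n/s+\sqrt n\le2n/s$ colors. If $\chi(G)>k$, we use at most $n$ colors, which is within a factor $n/k$ of the optimum. In both cases the ratio is at most $2n/2^L$. $\square$

| Problem | Previous | Randomized | Deterministic |
|---|---|---|---|
| Clique, Independent Set | $O\big(\frac{n(\log\log n)^2}{\log^3n}\big)$ [Fei04] | $n/2^{\Omega((\log n)^{1/3})}$ | $n/2^{\Omega((\log n)^{1/5})}$ |
| Chromatic Number | $O\big(\frac{n(\log\log n)^2}{\log^3n}\big)$ [Hal93] | $n/2^{\Omega((\log n)^{1/3})}$ | $n/2^{\Omega((\log n)^{1/5})}$ |

Figure 1: Polynomial time approximation ratios. For both problems, the ratio $n/2^{(\log n)^{3/4+\varepsilon}}$ is ruled out by [KP06] unless NP has randomized quasi-polynomial time algorithms.

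Our method leaves the following points open.

- **The exponent.** We do not close the gap between $1/3$ and $3/4$. With $k=s$, each of the $O(L)$ stages shrinks the vertex set by a factor $2^{O(L^2)}$. A loss of $2^{O(L)}$ per stage, with a matching branching factor, would give the exponent $1/2$ suggested by the integrality gaps of [Fei97, Tul09].
- **Constant $k$.** Here Theorem 3 finds a set of size $2^{\Omega(\sqrt{\log n})}$, which is smaller than the $n^{\Omega(1/k)}$ already known [BH92, AK98].
- **Derandomization.** Enumerating all seeds costs a factor $\log^2k$ in the exponent of the running time. We do not know how to reach the exponent $1/3$ deterministically.
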